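\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{tw}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\erfc}{\operatorname{erfc}}

\title{On a free boundary problem for the steady rise of a bubble
in a viscous liquid at an arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\bf Abstract}

We study a gas bubble with surface tension rising under gravity in an incompressible
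Navier--Stokes liquid that fills the rest of $\R^3$. We prove that a steady axisymmetric
solution exists whenever the Weber and Bond numbers are below an absolute constant,
with no restriction on the Reynolds number. For large Reynolds numbers these solutions
obey the drag law $C_D\sim 48/Re$ of Levich, including the correction $-2.21\,Re^{-1/2}$
predicted by Moore. At finite Weber number we show that every nondegenerate inviscid bubble
is a limit of viscous ones. The absence of tangential stress gives a Dirichlet condition for
the vorticity. Barriers built from the velocity potential and the unknown stream function
then confine the vorticity to a thin layer and a thin wake. The resulting iteration preserves
a bounded set in a strong norm and is continuous in a weaker one.

\section{Introduction}

How fast does a bubble rise in a liquid of small viscosity? The classical answer was given by
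Levich in 1949, see \cite{Le}. He assumed that the flow is close to the potential flow past a
sphere and equated its dissipation with the work of buoyancy. This gives the speed
$ga_0^2/(9\nu_0)$, where $g$ is the gravity, $a_0$ the radius and $\nu_0$ the kinematic viscosity.
Moore computed the next term from the boundary layer and the wake \cite{Mo1}, and then took the
deformation of the bubble into account \cite{Mo2}. Other derivations of the leading term are due to
Kang and Leal \cite{KL} and Stone \cite{St}. The inviscid shapes were computed by Miksis,
Vanden-Broeck and Keller \cite{MVK}. These works are formal or numerical. They take for granted
that the Navier--Stokes equations have steady solutions near the potential flow.

The rigorous theory covers a different regime. Steadily translating drops with a free surface were
constructed by Bemelmans \cite{Be}, Solonnikov \cite{So} and Eiter, Kyed and Shibata \cite{EKS}.
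Their solutions are perturbations of a drop at rest, so the Reynolds number is small.
For a rigid body, Weinberger \cite{We} and Serre \cite{Se} obtained steady falls for any data,
but their method does not identify the limit of vanishing viscosity. That limit has been justified for
certain steady plane flows, for instance by Pan and Zhao \cite{PZ} outside a rotating disc
and by Chen, Wang and Wang \cite{CWW} in a channel with the Navier condition. There the boundary is fixed
and the limit flow has no stagnation points. To our knowledge, the existence of a steadily rising bubble at large
Reynolds number has remained open, and so has the law of Levich, even for a bubble held spherical.

We solve both problems with ideas that Piasecki \cite{Pi} used for a compressible flow
through a cylinder with slip at the wall. He observes that the slip condition prescribes the vorticity
on the boundary with no loss of regularity relative to the velocity (see also \cite{CMR,MR}).
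He treats the direction of the underlying flow as time, and he bounds an iteration in a strong norm
while passing to the limit in a weaker one. In \cite{Pi} the viscosity and the domain are fixed
and the data are small. Here the same ideas are made to work uniformly in the viscosity, on an unknown
exterior domain, around a flow with two stagnation points.

Let us state the problem. The gas has constant pressure and negligible density and viscosity.
The bubble $K$ has volume $\frac43\pi a_0^3$, gravity points along $e_1$, and $\sigma_0$ is the surface
tension divided by the density of the liquid. We measure lengths in units of $a_0$ and velocities in units
of $ga_0^2/\nu_0$. Two parameters remain:
$$
\nu=\frac{\nu_0^2}{ga_0^3},\qquad b=\frac{g^2a_0^5}{\sigma_0\nu_0^2}.
$$
In the frame of the bubble, with $\Omega=\R^3\setminus K$ and $\Gamma=\partial K$, the equations are
\begin{equation}\label{main}
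\begin{array}{lcl}
v\cdot\nabla v-\nu\Delta v+\nabla q=0,\quad \dv v=0 &\mbox{in}&\Omega,\\
v\cdot n=0,\quad n\cdot\DD(v)\cdot\tau=0 &\mbox{on}&\Gamma,\\
\cH+b\,[\,q+\nu x_1-2\nu\, n\cdot\DD(v)\cdot n\,]={\rm const} &\mbox{on}&\Gamma,\\
v\to Ve_1\ \mbox{ as }|x|\to\infty,\qquad |K|=\frac{4\pi}{3}. &&
\end{array}
\end{equation}
Here $n$ is the unit normal pointing into the liquid, $\tau$ is any tangent vector, $\DD$ is the symmetric
gradient and $\cH=\dv_\Gamma n$. The unknowns are the surface $\Gamma$, the velocity $v$, the pressure $q$
(without its hydrostatic part) and the speed of rise $V$. The Reynolds, Weber and Bond numbers are
$Re=2V/\nu$, $We=2bV^2$ and $b\nu$.

We fix some conventions. Throughout, $\alpha=\frac12$, and $\Gamma$ is a surface of revolution about the
$x_1$-axis, diffeomorphic to a sphere. All functions are axisymmetric and all flows are free of swirl.
A solution has $\Gamma\in C^{2,\alpha}$, $v\in C^{1,\alpha}_{loc}(\overline\Omega)$,
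$q\in C^\alpha_{loc}(\overline\Omega)$ and is smooth in $\Omega$, so \eqref{main} holds pointwise.
We write $r$ for the distance to the axis, $\jb x=(1+|x|^2)^{1/2}$, and $f_1\asymp f_2$ when
$C^{-1}f_2\le f_1\le Cf_2$. Given a smooth reference surface $\Gamma_*$ with normal $n_*$, we put
$\Gamma_h=\{x+h(x)n_*(x):x\in\Gamma_*\}$. The main theorem is the following.

\begin{tw}\label{t1}
There are absolute constants $c_0,C>0$ such that \eqref{main} has a solution for all $\nu,b>0$ with
$b(1+\nu)\le c_0$. Its surface is a graph $\Gamma_h$ over the unit sphere, and
$$
\|h\|_{C^{2,\alpha}}\le Cb(1+\nu),\qquad C^{-1}\le V\le C .
$$
As $(\nu,b)\to(0,0)$, these solutions satisfy
\begin{equation}\label{LM}
V=\frac19\Big(1+\big(3m+o(1)\big)\sqrt\nu+O(b)\Big),\qquad
m=\frac{4\,(6\sqrt3+5\sqrt2-14)}{5\sqrt\pi}.
\end{equation}
\end{tw}

In terms of the drag coefficient $C_D=8\nu/(3V^2)$, \eqref{LM} is the formula of Levich and Moore:
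$$
C_D=\frac{48}{Re}\Big(1-\frac{\sqrt2\,m+o(1)}{\sqrt{Re}}+O(We)\Big),\qquad \sqrt2\,m=2.21\ldots
$$

For small $\nu$ the construction does not need the bubble to be nearly round. Let $U$ be the potential flow
past $\Gamma$ with velocity $e_1$ at infinity. Let $\kappa$ be the curvature of the meridian of $\Gamma$,
positive for a convex bubble, and set
$$
\cD(\Gamma)=2\int_\Gamma\kappa|U|^2\,dS .
$$
For the unit sphere $|U|=\frac32r$ on $\Gamma$, so $\cD=12\pi$. The formal limit of \eqref{main} as $\nu\to0$ is
\begin{equation}\label{lim}
\cH-\tfrac b2V^2|U|^2=c\quad\mbox{on }\Gamma,\qquad V\cD(\Gamma)=|K|=\tfrac{4\pi}3 .
\end{equation}
Let $(\Gamma_*,V_*,c_*)$ be a smooth solution for some $b=b_*\ge0$, with $V_*>0$ and with centroid at the origin.
For $z=(h,V,a,c)$ define, on the surface $\Gamma=\Gamma_h$,
\begin{equation}\label{F}
\cF_b(z)=\Big(\cH-\tfrac b2V^2|U|^2+ax_1-c,\ \ V\cD(\Gamma)-\tfrac{4\pi}3,\ \
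|K|-\tfrac{4\pi}3,\ \ \int_Kx_1\,dx\Big).
\end{equation}
The first component is pulled back to $\Gamma_*$. The multiplier $a$ and the last component remove the
invariance under translations. By Lemma \ref{lpot} below, $\cF_b$ is a smooth map from a neighbourhood of
$z_*=(0,V_*,0,c_*)$ in $C^{2,\alpha}\times\R^3$ to $C^\alpha\times\R^3$. We call the solution
\emph{nondegenerate} if $D\cF_{b_*}(z_*)$ is invertible.

\begin{tw}\label{t2}
Let $(\Gamma_*,V_*,c_*)$ be a nondegenerate solution of \eqref{lim}. If $b>0$ is close to $b_*$ and
$0<\nu\le\nu_1$, with $\nu_1$ independent of $b$, then \eqref{main} has a solution with $\Gamma=\Gamma_h$ and
\begin{equation}\label{est}
\|v-VU\|_{L_\infty}\le C\nu^{1/12},\qquad \|\rot v\|_{L_2}\le C\nu^{1/4},\qquad
\big|V\cD(\Gamma)-\tfrac{4\pi}3\big|\le C\nu^{1/2}.
\end{equation}
Moreover, $(h,V)\to(0,V_*)$ in $C^{2,\alpha}\times\R$ as $(\nu,b)\to(0,b_*)$.
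\end{tw}

We verify nondegeneracy only for the sphere, which is all that Theorem \ref{t1} needs.
No claim is made about uniqueness or stability.

The main obstacle is that the vorticity does not become small. It is of order one on $\Gamma$,
and it passes a stagnation point before it enters an infinite wake. We have to show that it occupies
a small set. A second obstacle is that the viscous stress depends on as many derivatives of
$\Gamma$ as the curvature does, so an iteration for the surface gains no regularity.

To set up the iteration, put $u=v/V$, $p=q/V^2$ and
$$
\eps=\nu/V,\qquad \ell=\sqrt\eps .
$$
We write the Stokes stream function as $\psi=r^2\varphi$, so that in the coordinates $(x_1,r)$
\begin{equation}\label{u}
u=(u_1,u_r)=(2\varphi+r\partial_r\varphi,\,-r\partial_1\varphi),\qquad
\partial_ru_1-\partial_1u_r=r\Delta_5\varphi .
\end{equation}
The operator $\Delta_5=\partial_1^2+\partial_r^2+\frac3r\partial_r$ is the Laplacian in the domain
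$\Omega_5\subset\R^5$ obtained by rotating the meridian section $\Omega_2\subset\{r>0\}$ of $\Omega$.
This device, and the maximum principle for the vorticity divided by $r$, are classical \cite{Ni,UY}.
Given $\Gamma$ and a function $\bar\zeta$, we consider the system
\begin{equation}\label{lin}
\begin{array}{lll}
\Delta_5\varphi=\bar\zeta\ \mbox{ in }\Omega_5, & \varphi=0\ \mbox{ on }\Gamma, &
\varphi\to\frac12\ \mbox{ as }|x|\to\infty,\\[2pt]
L\zeta:=u\cdot\nabla\zeta-\eps\Delta_5\zeta=0\ \mbox{ in }\Omega_5,\quad &
\zeta=2\kappa\,\partial_n\varphi\ \mbox{ on }\Gamma,\quad & \zeta\to0\ \mbox{ as }x_1\to-\infty .
\end{array}
\end{equation}
It consists of two linear problems, solved in turn. We require $\zeta$ to be bounded and the last limit to be
uniform in $r$. If $\zeta=\bar\zeta$, then $u$ is a Navier--Stokes flow with no tangential stress on $\Gamma$.

Section \ref{s2} contains the pointwise bounds for \eqref{lin}. In Section \ref{s3} we solve this
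system and estimate the normal stress. Section \ref{s4} expresses the drag through the dissipation and
finds the constant $m$. The theorems are proved in Section \ref{s5}. The Appendix collects
auxiliary facts.

\section{A priori bounds}\label{s2}

We fix $\Gamma_*$ and let $\Gamma=\Gamma_h$ with $\|h\|_{C^{2,\alpha}}\le\delta_0$, where $\delta_0$ is small.
Let $\Theta_h(x)=x+\chi(x)h(x_*)n_*(x_*)$, where $x_*$ is the point of $\Gamma_*$ nearest to $x$ and $\chi$ is
a fixed cut-off function equal to $1$ near $\Gamma_*$. This diffeomorphism maps $\Gamma_*$ onto $\Gamma_h$.
Let $d$ be the distance to $\Gamma$. Let $\rho$ be the minimum of $1$ and the distance to the two poles,
that is, to the points where $\Gamma$ meets the axis. We use $dx$ for the measure in $\R^3$ and $dX$ for the
measure in $\R^5$. On axisymmetric functions, $dX=\pi r^2dx$.

Denote by $\varphi_0$ the solution of \eqref{lin}$_1$ with $\bar\zeta=0$, and let $\psi_0=r^2\varphi_0$.
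The corresponding velocity is $U$. We write $U=\nabla s$, where $s-x_1\to0$ at infinity.
The potential $s$ will play the role of time. The next lemma is proved in the Appendix.

\begin{lem}\label{lpot}
For each $\alpha'\in(0,\alpha]$ the map $h\mapsto\varphi_0\circ\Theta_h$ is smooth from $C^{2,\alpha'}$ to
$C^{2,\alpha'}$. Uniformly in $h$, the function $\varphi_0$ is bounded in $C^{2,\alpha}$ and
$$
\varphi_0\asymp\min(d,1),\qquad |1-2\varphi_0|+\jb x|\nabla\varphi_0|\le C\jb x^{-3},\qquad |U|\asymp\rho .
$$
Moreover, $\Delta_5s=-2\partial_1\varphi_0$.
\end{lem}

Fix $R_0$ such that $\Gamma\subset\{|x|<R_0/2\}$ and $|U-e_1|\le\frac1{10}$ for $|x|\ge R_0$.
Put $S_0=\Omega\cap\{|x|<R_0\}$ and $S_R=\{R\le|x|<2R\}$ for $R=2^jR_0$, $j\ge0$, in either dimension.
The vorticity will be compared with the weight
\begin{equation}\label{E}
E=\Big(\frac{\ell}{\theta(x)}\Big)^{7/4}\Big(1+\frac{\psi_0}{\theta(x)}\Big)^{-4},\qquad
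\theta(x)=\ell+\eps\jb x .
\end{equation}
Let $M$ be an upper bound, uniform in $h$, for $2|\kappa|(|\nabla\varphi_0|+1)$ on $\Gamma$.
In Sections \ref{s2}--\ref{s4} we assume that
\begin{equation}\label{adm}
|\bar\zeta|\le\min(M,BE),\qquad \|\bar\zeta\|_{C^\alpha}\le A\eps^{-\alpha}
\end{equation}
for some $A,B\ge1$, and that $\eps$ is small depending on $A$ and $B$. Unless stated otherwise,
constants $C$ are independent of $A,B,\eps,h,\bar\zeta$. The symbol $o(1)$ refers to $\eps\to0$ with
$A,B$ fixed. In Sections \ref{s2} and \ref{s3} it is uniform in $h$ and $\bar\zeta$.

We first show that such a vorticity induces a small velocity. Define
\begin{equation}\label{cE}
\cE=\int_\Omega r^2\bar\zeta^2\,dx+2\int_\Gamma\kappa|u|^2\,dS .
\end{equation}

\begin{lem}\label{lvel}
Problem \eqref{lin}$_1$ has a unique solution $\varphi=\varphi_0+f$. The function $|f|+\jb r|\nabla f|$ tends to
zero at infinity, and
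\begin{equation}\label{f1}
|f|+\jb r|\nabla f|\le CB\ell^{1/6},\qquad \|f\|_{C^{1,\alpha}(S_0)}\le CB\ell^{1/10},\qquad
\|f\|_{C^{2,\alpha}(S_0)}\le CA\eps^{-\alpha},
\end{equation}
\begin{equation}\label{f2}
\int_\Omega r^2\bar\zeta^2\,dx+\int_\Gamma r^2|\partial_nf|\,dS+|\cE-\cD(\Gamma)|\le CB^2\ell .
\end{equation}
In particular, everywhere in $\Omega$,
\begin{equation}\label{rel}
|\psi-\psi_0|\le o(1)\,\psi_0,\qquad |u-U|\le o(1)\,|U| .
\end{equation}
\end{lem}

\textbf{Proof.} We begin with some integrals of $E$. In $S_0$ we have $\psi_0\asymp r^2d$. Near $\Gamma$, the value
of $r$ changes by a bounded factor along each normal, and $r^{-2}$ is integrable over $\partial\Omega_5$.
Hence $S_0\cap\{\psi_0\le t\}$ has five-dimensional measure at most $Ct$, and $\int_{S_0}E\,dX\le C\ell$.
In $S_R$ we have $\psi_0\asymp r^2$, so
\begin{equation}\label{shell}
\int_{S_R}r^jE^k\,dX\le CR\,\Big(\frac{\ell}{\theta(R)}\Big)^{7k/4}\theta(R)^{2+j/2}
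\qquad\mbox{if } j+4<8k .
\end{equation}
If in addition $\frac74k-2-\frac j2>1$, the sum of the right-hand sides over $R$ is at most $C\ell^{1+j/2}$.
Using also \eqref{shell} with $(j,k)=(0,1)$, we get
\begin{equation}\label{int}
\int_{\Omega_5}\Big(E^2+\jb r^4E^4+\jb r^6E^6+\jb x^{-3}E\Big)\,dX\le C\ell .
\end{equation}

The Green function of $\Omega_5$ satisfies $0\le G(x,y)\le C|x-y|^{-3}$. Gradient estimates on balls of radius
comparable to $\min(|x-y|,\jb x)$ give $|\nabla_xG|\le C(|x-y|^{-4}+\jb x^{-1}|x-y|^{-3})$.
Let $f=-\int G\bar\zeta$. Since $\jb{r(x)}\le\jb{r(y)}+|x-y|$,
$$
(|f|+\jb r|\nabla f|)(x)\le CB\int_{\Omega_5}\Big(\frac1{|x-y|^3}+\frac{\jb{r(y)}}{|x-y|^4}\Big)E(y)\,dY .
$$
The kernels $|x|^{-3}$ and $|x|^{-4}$ belong to $L_{6/5}$ in the unit ball of $\R^5$. Outside this ball they belong
to $L_2$ and $L_{4/3}$ respectively. H\"older's inequality and \eqref{int} give the first bound in \eqref{f1}.
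They also give the decay, since a convolution of functions in dual spaces $L_k$, $L_{k'}$, $1<k<\infty$, vanishes at
infinity. The other two bounds follow from the local $W^2_{10}$ and Schauder estimates \cite{GT}.
Uniqueness follows from the maximum principle.

The Poisson kernel of $\Omega_5$ has total mass $1-2\varphi_0$. Therefore
\begin{equation}\label{pois}
\begin{aligned}
\int_\Gamma r^2\partial_nf\,dS&=-\int_\Omega r^2\bar\zeta\,(1-2\varphi_0)\,dx,\\
\int_\Gamma r^2|\partial_nf|\,dS&\le\int_\Omega r^2|\bar\zeta|\,(1-2\varphi_0)\,dx .
\end{aligned}
\end{equation}
As $|u|=r|\partial_n\varphi|$ on $\Gamma$, \eqref{f2} follows from \eqref{int}. Finally $f=0$ on $\Gamma$, so
$|f|\le o(1)\min(d,1)$ and $|u-U|\le o(1)\min(d+r,1)$. Lemma \ref{lpot} turns this into \eqref{rel}. $\square$

\medskip
The bound \eqref{rel} is relative, and it holds up to the poles. Thus $u\cdot\nabla s=(1+o(1))|U|^2$, and
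$s$ increases along the streamlines of $u$. To use this we need a maximum principle in unbounded sets.

\begin{lem}\label{lmax}
Let $O\subset\Omega_5$ be open and let $w\in C(\overline O)\cap C^2(O)$ be bounded from above.
Suppose that $Lw\le0$ in $O$, $w\le0$ on $\partial O$, and $\limsup w\le0$ as $x_1\to-\infty$, uniformly in $r$.
Then $w\le0$.
\end{lem}

\textbf{Proof.} Suppose that $w_0=\sup w>0$, and choose $T$ so that $w<w_0/2$ for $x_1\le-T$.
The function $P=x_1+\frac12\jb x$ tends to infinity in $\{x_1\ge-T\}$, and $LP>0$ for $|x|\ge R_0$.
For $\mu>0$ let $x_\mu$ maximize $w-\mu P$ in $\overline O\cap\{x_1\ge-T\}$. Then $w(x_\mu)\to w_0$ as $\mu\to0$,
so $x_\mu$ is an interior point for small $\mu$. There $\mu LP\le Lw\le0$, whence $|x_\mu|<R_0$.
So $w_0$ is attained in $O$, which contradicts the strong maximum principle. $\square$

\medskip
The next lemma is the central estimate. Its constant does not depend on $B$, and this will close the iteration.

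\begin{lem}\label{lvor}
Every solution $\zeta$ of \eqref{lin}$_2$ satisfies $|\zeta|\le M$ and
\begin{equation}\label{z1}
|\zeta|\le Ce^s\Big(1+\frac\psi\ell\Big)^{-4},
\end{equation}
\begin{equation}\label{z2}
|\zeta|\le C\Big(\frac\ell{\theta(s)}\Big)^{7/4}\Big(1+\frac\psi{\theta(s)}\Big)^{-4}\le B_0E,
\end{equation}
where $B_0$ is independent of $A$ and $B$.
\end{lem}

\textbf{Proof.} The boundary values are bounded by $M$, so $|\zeta|\le M$ by Lemma \ref{lmax}.
Since $Le^{x_1}\ge0$ for $x_1<-R_0$, the same lemma gives
\begin{equation}\label{z0}
|\zeta|\le M\min(1,e^{x_1+R_0})\le Ce^s .
\end{equation}
The remaining barriers are functions $W(s,\psi)$. From \eqref{u} we have $u\cdot\nabla\psi=0$, $|\nabla\psi|=r|u|$
and $\Delta_5\psi=4u_1+r^2\bar\zeta$. Hence
\begin{equation}\label{LW}
\begin{aligned}
LW={}&W_s\,(u\cdot U-\eps\Delta_5s)\\
&-\eps\Big[W_{\psi\psi}\,r^2|u|^2+W_\psi(4u_1+r^2\bar\zeta)+2W_{s\psi}\,U\cdot\nabla\psi+W_{ss}|U|^2\Big].
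\end{aligned}
\end{equation}

\emph{The boundary layer.} Take $W=e^s\psi^{-4}$ in $O=\{\psi>\Lambda\ell\}$, where $\Lambda\ge1$.
Since $r^2\le C(1+\psi)$, in $O$ we have
$$
\eps r^2\psi^{-2}\le C(\Lambda^{-2}+\ell),\qquad \eps(1+r^2)\psi^{-1}\le C\ell .
$$
With \eqref{rel} and $|\bar\zeta|\le M$, formula \eqref{LW} gives
$$
LW\ge W\Big[\Big(\frac12-C\Lambda^{-2}-C\ell\Big)|U|^2-C\ell\Big].
$$
Near the poles $\psi\le C\rho^3$, so $|U|^2\ge C^{-1}\ell^{2/3}$ in $O$. Thus $LW\ge0$ if $\Lambda$ is a large fixed
constant and $\eps$ is small. By \eqref{z0}, Lemma \ref{lmax} applies to $\pm\zeta-C(\Lambda\ell)^4W$.
This proves \eqref{z1} in $O$. Outside $O$ it follows from \eqref{z0}.

\emph{The wake.} Let $\mathcal Mk=-\frac74k-(\eta+4)k'-2\eta k''$ for functions of $\eta\ge0$. We have
$\mathcal Me^{-\eta/2}=\frac14e^{-\eta/2}$, and $(1+\eta)^4\mathcal M(1+\eta)^{-4}\to\frac94$ as $\eta\to\infty$.
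So we can fix $\mu,c_1>0$ such that $k=e^{-\eta/2}+\mu(1+\eta)^{-4}$ satisfies
$$
\mathcal Mk\ge c_1k,\qquad k\asymp(1+\eta)^{-4},\qquad (1+\eta)|k'|+(1+\eta)^2|k''|\le Ck .
$$
In $O=\{s>s_1\}$ take
$$
W=\tilde\theta^{-7/4}k(\eta),\qquad \tilde\theta=\ell+\eps(s-s_1),\qquad \eta=\psi/\tilde\theta .
$$
Let $\mu_1=\sup_O(|U-e_1|+|1-2\varphi_0|)$, which is small for large $s_1$. In $O$ the quantities $u\cdot U$, $u_1$
and $r^2|u|^2/(2\psi)$ are equal to $1+O(\mu_1)+o(1)$. Also
$r^2|\bar\zeta|\le CB\psi_0E\le CB\ell$. The terms of \eqref{LW} containing $\Delta_5s$, $W_{s\psi}$ and $W_{ss}$ are
bounded by $C\eps\tilde\theta^{-11/4}k$ times $\eps$, $\eps\tilde\theta^{-1/2}$ and $\eps^2\tilde\theta^{-1}$
respectively. Since $\tilde\theta\ge\ell$, we obtain
$$
LW=\eps\tilde\theta^{-11/4}\big[\mathcal Mk+(O(\mu_1)+o(1))\,k\big]\ge0
$$
for a large fixed $s_1$ and small $\eps$. On $\{s=s_1\}$ we have $|\zeta|\le C\ell^{7/4}W$ by \eqref{z1},
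and Lemma \ref{lmax} extends this to $O$. This is the first inequality of \eqref{z2} for $s>s_1$.
For $s\le s_1$ it follows from \eqref{z1}, because $\ell\le\theta(s)\le2\ell\jb s$.

It remains to replace $\theta(s)$ by $\theta(x)$. They are comparable unless $r\asymp|x|$ is large.
In that case $\theta(s)\le C\theta(x)\le C\psi$. For $t\le C\psi$ the function $t^{-7/4}(1+\psi/t)^{-4}$ is comparable to
$t^{9/4}\psi^{-4}$, which increases with $t$. $\square$

\section{Solution of the linear system}\label{s3}

We now solve \eqref{lin}$_2$. For derivatives we use only elliptic estimates on the scale $\eps$.
They are crude, but the derivatives of $\zeta$ enter the stress with a factor $\eps$.

\begin{lem}\label{llin}
Problem \eqref{lin}$_2$ has a unique solution. It satisfies $\|\zeta\|_{C^\alpha}\le A_0\eps^{-\alpha}$, with $A_0$
independent of $A$ and $B$. In $S_0$,
\begin{equation}\label{grad}
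\eps|\nabla\zeta|\le C(\eps/d)^{1-\alpha}\quad\mbox{if }d\le\eps,\qquad
\eps|\nabla\zeta|\le CE\quad\mbox{if }d\ge\eps .
\end{equation}
\end{lem}

\textbf{Proof.} Solve the Dirichlet problem in $\Omega_5\cap\{|x|<R\}$ with $\zeta=0$ for $|x|=R$.
These solutions obey \eqref{z0}, and a subsequence converges to a solution as $R\to\infty$.
It is unique by Lemma \ref{lmax}.

In the variable $y=x/\eps$ the equation reads $u\cdot\nabla\zeta=\Delta\zeta$, with $u$ bounded.
By \eqref{f1} the boundary values are bounded in $C^\alpha$. Given a boundary point $y_0$, let $d_0$ be the distance
to the unit ball that touches the boundary at $y_0$ from inside the bubble. For large $C$ the function
$|y-y_0|^\alpha+Cd_0^\alpha$ is a supersolution in a neighbourhood of $y_0$ of fixed size.
Hence $|\zeta(x)-\zeta(x_0)|\le C(|x-x_0|/\eps)^\alpha$ for $x_0\in\Gamma$.

Now apply the interior gradient estimate on balls of radius $\frac12\min(d,\eps)$. It gives the first bound in
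\eqref{grad}, and $\eps|\nabla\zeta|\le C$ for $d\ge\eps$. These imply the H\"older bound.
The second bound in \eqref{grad} follows from \eqref{z2}, since in $S_0$ the weight $E$ changes by a bounded
factor on such a ball. $\square$

\medskip
Next we define a pressure, even when $\zeta\ne\bar\zeta$. Consider in $\Omega_2$ the equation
\begin{equation}\label{Phi}
(\partial_1\Phi,\partial_r\Phi)=\zeta\,(\partial_1\psi,\partial_r\psi)
+\eps\,(r\partial_r\zeta+2\zeta,\,-r\partial_1\zeta).
\end{equation}
The curl of the right-hand side is $rL\zeta=0$, and $\Omega_2$ is simply connected. So \eqref{Phi} determines
$\Phi$ up to a constant. We put $p=\Phi-\frac12|u|^2$ and write the normal stress on $\Gamma$ as
\begin{equation}\label{R}
\begin{gathered}
-p+2\eps\,n\cdot\DD(u)\cdot n=\tfrac12|U|^2+\cR,\\
\cR=\tfrac12(|u|^2-|U|^2)-\Phi+2\eps\,n\cdot\DD(u)\cdot n .
\end{gathered}
\end{equation}

\begin{lem}\label{lstress}
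The function $\Phi$ is of class $C^\alpha$ up to $\Gamma$. If it is normalized to vanish at the upstream pole,
then $\|\cR\|_{C^\alpha(\Gamma)}=o(1)$.
\end{lem}

\textbf{Proof.} By \eqref{f1}, the first and last terms of $\cR$ are bounded in $C^\alpha$ by $CB\ell^{1/10}$
and $CA\eps^{1-\alpha}$. By \eqref{z2} and \eqref{grad}, in a collar of $\Gamma$ of fixed width
\begin{equation}\label{gPhi}
|\nabla\Phi|\le CE+C(\eps/d)^{1-\alpha}\mathbf 1_{\{d\le\eps\}} .
\end{equation}
Join two points of the collar at a small distance $t$ by a path that first moves away from $\Gamma$ by $t$,
then runs along $\Gamma$, and then returns. Integration of \eqref{gPhi} gives
\begin{equation}\label{mod}
|\Phi(x)-\Phi(y)|\le C\big(|x-y|+\eps^{1-\alpha}|x-y|^\alpha\big).
\end{equation}
So the functions $\Phi$ are equicontinuous up to $\Gamma$. By \eqref{gPhi} their gradients tend to zero in $L_1$.
Hence $\sup_\Gamma|\Phi|=o(1)$. Together with \eqref{mod} this gives, for every small $t>0$,
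$$
[\Phi]_{C^\alpha(\Gamma)}\le C(t^{1-\alpha}+\eps^{1-\alpha})+o(1)\,t^{-\alpha}.
$$
We let $\eps\to0$ and then $t\to0$. $\square$

\section{Bounds on the drag}\label{s4}

In this section we assume that $\zeta=\bar\zeta$. The drag is then of order $\eps$, which is too small to be
read off from Lemma \ref{lstress}. We obtain it from the energy balance, as Levich did.

\begin{lem}\label{ldrag}
The pair $(u,p)$ is smooth in $\Omega$ and solves the Navier--Stokes equations with viscosity $\eps$.
It satisfies \eqref{main}$_2$, $u\to e_1$ at infinity, and
\begin{equation}\label{drag}
\int_\Gamma\big(-p+2\eps\,n\cdot\DD(u)\cdot n\big)\,n_1\,dS=2\eps\int_\Omega|\DD(u)|^2dx=\eps\,\cE .
\end{equation}
\end{lem}

\textbf{Proof.} Smoothness follows by elliptic regularity, applied in turn to the two equations \eqref{lin}.
By \eqref{u},
$$
u\cdot\nabla u=\tfrac12\nabla|u|^2-\zeta\nabla\psi,\qquad \Delta u=(r\partial_r\zeta+2\zeta,\,-r\partial_1\zeta).
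$$
So \eqref{Phi} is the momentum equation. The boundary conditions follow from \eqref{bv} in the Appendix,
and the limit at infinity from Lemma \ref{lvel}.

Let $w=u-e_1$. In the rest of this proof constants may depend on $\eps$ and $B$. We claim that
\begin{equation}\label{ann}
\int_{\Omega\cap\{|x|<R\}}|w|^2dx\le CR^{1/2}.
\end{equation}
Since $U-e_1\in L_2$, it suffices to consider $u-U$. Let $f_T$ and $w_T$ be the parts of $f$ and $u-U$ generated by
the restriction of $\zeta$ to $S_T$. Hardy's inequality in the four transversal variables and \eqref{shell} give
$$
\int_\Omega|w_T|^2dx\le C\int_{\Omega_5}\Big(\frac{f_T^2}{r^2}+|\nabla f_T|^2\Big)dX
\le C\int_{S_T}r^2\zeta^2\,dX\le C\jb T^{1/2}.
$$
We use this for $T\le2R$. For $T>2R$ and $|x|<R$, the bounds on $G$ give
$|w_T|\le CT^{-3}\int_{S_T}|\zeta|\,dX\le CT^{-7/4}$. Summing the $L_2$ norms over $T$ yields \eqref{ann}.
As $\rot w\in L_2$ and $\dv w=0$, it also follows that $\|\nabla w\|_{L_2(S_R)}$ is bounded.

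Let $\chi_R$ be a standard cut-off function, equal to $1$ for $|x|\le R$ and to $0$ for $|x|\ge2R$.
The Bogovskii operator \cite[Ch.~III]{Ga} provides $\beta_R\in H^1_0(S_R)$ with $\dv\beta_R=-w\cdot\nabla\chi_R$ and
$\|\nabla\beta_R\|_{L_2}\le CR^{-1}\|w\|_{L_2(S_R)}$. We test the momentum equation with $\chi_Rw+\beta_R$.
The stress on $\Gamma$ is normal and $w\cdot n=-n_1$, so the boundary term is the left-hand side of \eqref{drag}.
The convective term equals
$$
-\int_{S_R}\Big(\tfrac12|w|^2\,u\cdot\nabla\chi_R+w\cdot(u\cdot\nabla\beta_R)\Big)dx=O(R^{-1/2}).
$$
The viscous term is $2\eps\int\chi_R|\DD(u)|^2dx+O(R^{-3/4})$. This proves the first equality in \eqref{drag}.

For the second, we use $2|\DD(u)|^2=|\rot u|^2+2\dv(u\cdot\nabla u)$, and
$(u\cdot\nabla u)\cdot n=-\kappa|u|^2$ on $\Gamma$. After multiplication by $\chi_R$ the only error term is a multiple of
$$
\int(u\cdot\nabla w)\cdot\nabla\chi_R\,dx=-\int w\cdot(w\cdot\nabla)\nabla\chi_R\,dx-\int w\cdot\nabla\partial_1\chi_R\,dx .
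$$
The last integral vanishes, and the one before it is $O(R^{-3/2})$. $\square$

\medskip
By \eqref{f2}, $\cE=\cD(\Gamma)+O(\ell)$. For a nearly round bubble we can identify the remainder.
The limit profiles that appear below are those found formally in \cite{Mo1}.

\begin{lem}\label{lmoore}
Let $\Gamma_*$ be the unit sphere. Along any sequence of solutions with $\zeta=\bar\zeta$, with $A,B$ fixed,
$\eps\to0$ and $\|h\|_{C^{2,\alpha}}\to0$, we have
$$
\cE=\cD(\Gamma)-12\pi\,(m+o(1))\,\ell .
$$
\end{lem}

\textbf{Proof.} \emph{Change of variables.} For the sphere $\varphi_0=\frac12(1-|x|^{-3})$ and
$s=x_1(1+\frac12|x|^{-3})$. Hence $\kappa\to1$, $\partial_n\varphi_0\to\frac32$, $\partial_nf\to0$ and $\zeta\to3$,
uniformly on $\Gamma$. By \eqref{f2} and \eqref{pois},
$$
\cE-\cD(\Gamma)=\int_\Omega r^2\zeta\,\big(\zeta-6(1-2\varphi_0)\big)\,dx+o(\ell).
$$
Put $\eta=\psi/\ell$. The map $(s,\eta):\Omega_2\to\R\times(0,\infty)$ is proper and has Jacobian $r\,u\cdot U/\ell>0$.
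So it is a diffeomorphism. In these von Mises variables we write $\zeta=Z_\eps(s,\eta)$, and
\begin{equation}\label{m1}
\frac{\cE-\cD(\Gamma)}{2\pi\ell}=\iint\frac{r^2}{u\cdot U}\,Z_\eps\big(Z_\eps-6(1-2\varphi_0)\big)\,ds\,d\eta+o(1).
\end{equation}
For fixed $(s,\eta)$ we have $r^2\to J(s):=(1-\frac49s^2)_+$. If $|s|<\frac32$, then $\varphi_0\to0$ and
$r^2/(u\cdot U)\to\frac49$. If $|s|>\frac32$, this quotient tends to zero. It is bounded by $C(1+\ell\eta)$ everywhere,
and by $C\ell\eta$ for $|s|\ge2$. In the wake we also use the slow time $t=\ell s$ and write
$\zeta=Y_\eps(t,\eta)$. For fixed $t,\eta>0$ we have $r^2/\ell\to2\eta$ and $u\cdot U\to1$.
Along a subsequence, $Z_\eps$ and $Y_\eps$ converge weakly$^*$ in $L_\infty$ to functions $Z$ and $Y$.

\emph{The limit equations.} The adjoint of $\Delta_5$ with respect to $dx$ is
$\Delta^*=\partial_1^2+\partial_r^2-\frac1r\partial_r$. We have $\Delta^*\psi=r^2\zeta$ and $\Delta^*s=2\partial_1\varphi_0$.
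For $F\in C_c^\infty(\R\times(0,\infty))$ the equation $L\zeta=0$ gives
\begin{equation}\label{m2}
\iint Z_\eps\,\frac{u\cdot\nabla F+\eps\Delta^*F}{u\cdot U}\,ds\,d\eta=0,
\end{equation}
where
\begin{equation}\label{m3}
\begin{aligned}
u\cdot\nabla F+\eps\Delta^*F={}&(u\cdot U)F_s+r^2|u|^2F_{\eta\eta}\\
&+\ell r^2\zeta F_\eta+2\ell\,U\cdot\nabla\psi\,F_{s\eta}+\eps|U|^2F_{ss}+\eps\Delta^*s\,F_s .
\end{aligned}
\end{equation}
On the support of $F$ we have $u\cdot U\ge C^{-1}\ell^{2/3}$, so the second line disappears in the limit. Thus
\begin{equation}\label{m4}
Z_s=J(s)Z_{\eta\eta}\qquad\mbox{in }\R\times(0,\infty).
\end{equation}
In particular $Z$ is weakly continuous in $s$, and is independent of $s$ on each side of $[-\frac32,\frac32]$.
By \eqref{z1}, $Z=0$ for $s\le-\frac32$.

Next take $F=\chi(s)F_1(\ell s,\eta)$, where $F_1\in C_c^\infty(\R\times(0,\infty))$ and $\chi$ rises from $0$ to $1$ on
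$[2,3]$. On its support $r^2\le C\ell$, $u\cdot U\asymp1$ and $s\le C/\ell$. The second line of \eqref{m3} is $O(\ell)$
for $s\le3$ and $O(\ell^2)$ for $s\ge3$, so it again contributes $o(1)$. We get
\begin{equation}\label{m5}
\int_0^\infty Z(\tfrac32,\eta)F_1(0,\eta)\,d\eta+\iint_{t>0}Y\,(\partial_tF_1+2\eta\,\partial_\eta^2F_1)\,dt\,d\eta=0 .
\end{equation}

\emph{Strong convergence.} We treat both regimes together. Let $t=\lambda s$, where either $\lambda=1$ and
$|t|<\frac32$, or $\lambda=\ell$ and $t>0$. On compact sets of such $t$ and of $\eta>0$ we have
$$
r^2\asymp\lambda,\qquad |U|\asymp1,\qquad dx\asymp\frac\ell\lambda\,dt\,d\eta,\qquad
|\partial_\eta\zeta|\le C\frac\ell r|\nabla\zeta| .
$$
For a fixed test function $F(t,\eta)\ge0$, the expression \eqref{m3} is $O(\lambda)$. Testing
$L(\zeta^2)=-2\eps|\nabla\zeta|^2$ with $F$ therefore gives
\begin{equation}\label{m6}
\int F|\nabla\zeta|^2dx\le\frac C\ell,\qquad\mbox{and so}\qquad \iint F|\partial_\eta\zeta|^2\,dt\,d\eta\le C .
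\end{equation}
Now test $L\zeta=0$ with $F=\gamma(t)k(\eta)$, where $k$ is a fixed test function:
$$
2\pi\ell\iint\zeta\,\gamma'k\,dt\,d\eta=\eps\int\Big(\nabla\zeta\cdot\nabla F-\frac2r\,\partial_r\zeta\,F\Big)dx .
$$
Here $|\nabla F|+|F|/r\le C(\lambda|\gamma'|+\sqrt\lambda\,|\gamma|/\ell)$. By \eqref{m6},
$$
\Big|\iint\zeta\,\gamma'k\,dt\,d\eta\Big|\le C\big(\|\gamma\|_{L_2}+\ell\|\gamma'\|_{L_2}\big).
$$
So $\int\zeta k\,d\eta$ is, locally in $t$, the sum of a bounded sequence in $H^1$ and a sequence tending to zero in $L_2$.
It is therefore compact in $L_2$. By \eqref{m6}, finitely many such averages approximate $\zeta$ locally in $L_2$,
uniformly in $\eps$. Hence $Z_\eps\to Z$ for $|s|<\frac32$ and $Y_\eps\to Y$ for $t>0$, strongly in $L_{2,loc}$.

\emph{Identification of the limits.} Choose $\delta_\eps\to0$ with $\delta_\eps>\sup_\Gamma|\zeta-3|$.
The function $(|\zeta-3|-\delta_\eps)_+$ is a subsolution that vanishes near $\Gamma$. For $\lambda=1$ it satisfies
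\eqref{m6} even if $F$ does not vanish at $\eta=0$. Thus $\int_I|Z-3|^2ds\le C\eta$ for compact
$I\subset(-\frac32,\frac32)$ and small $\eta$. Bounded solutions of the heat equation on a half-line are determined
by their initial and boundary values. So \eqref{m4} gives
$$
Z=3\erfc\frac{\eta}{2\sqrt{j(s)}},\qquad j(s)=\int_{-3/2}^sJ\qquad (s>-\tfrac32),\qquad j(\tfrac32)=2 .
$$
Write $\eta=|y|^2/2$ with $y\in\R^4$. Then \eqref{m5} says that $Y$ solves the heat equation for $y\ne0$, with initial
value $Z(\frac32,\cdot)$. Since $Y$ is bounded, the singularity at $y=0$ is removable and $Y$ is unique.
It follows that $Y=-\partial_\eta Q$, where $Q$ is the radial solution of the heat equation in $\R^2$,
again with $\eta=|y|^2/2$, starting from $Q_0(\eta)=\int_\eta^\infty Z(\frac32,\cdot)$. The energy identity for $Q$ reads
$$
\iint_{t>0}2\eta Y^2\,dt\,d\eta=\frac12\int_0^\infty Q_0^2\,d\eta .
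$$

\emph{The constant.} We pass to the limit in \eqref{m1}. By \eqref{z1}, the region $s\le-2$ contributes $O(\ell)$,
and for $|s|\le2$ the integrand is at most $C(1+\eta)^{-3}$. For $s\ge2$, \eqref{z2} gives
$|Y_\eps|\le C(1+t)^{-7/4}(1+\eta/(1+t))^{-4}$. Hence the term containing $1-2\varphi_0=O(s^{-3})$ contributes
$O(\ell)$, and $\eta Y_\eps^2$ has an integrable majorant in $(t,\eta)$. The limit of \eqref{m1} is therefore
\begin{equation}\label{m7}
\frac49\int_{-3/2}^{3/2}\int_0^\infty Z(Z-6)\,d\eta\,ds+\frac12\int_0^\infty Q_0^2\,d\eta .
\end{equation}
We use the elementary integrals
$$
\int_0^\infty\erfc=\frac1{\sqrt\pi},\qquad \int_0^\infty\erfc^2=\frac{2-\sqrt2}{\sqrt\pi},\qquad
\int_0^\infty\Big(\int_y^\infty\erfc\Big)^2dy=\frac{\sqrt2-1}{3\sqrt\pi}.
$$
With $s=-\frac32y$ we have $2j=(1-y)^2(2+y)$, so $\int_{-3/2}^{3/2}\sqrt{2j}\,ds=\frac65(3\sqrt3-2)$.
Thus \eqref{m7} equals
$$
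-\frac8{\sqrt\pi}\cdot\frac65(3\sqrt3-2)+\frac{24(2-\sqrt2)}{\sqrt\pi}=-6m .
$$
The limit does not depend on the subsequence, and the lemma follows. $\square$

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s5}

We first prove Theorem \ref{t2}. Applied to the sphere, it gives Theorem \ref{t1} for small $\nu$.
The other values of $\nu$ are handled by an energy estimate.

\medskip
{\bf Proof of Theorem \ref{t2}.} We use the maximum of the norms on product spaces.
By the inverse function theorem we may decrease $\delta_0<V_*/2$ so that the following holds for $b$ near $b_*$.
The map $\cF_b$ is injective on the closed ball $\|z-z_*\|\le\delta_0$, the image of this ball contains a fixed
neighbourhood of zero, and $\cF_b^{-1}$ is Lipschitz there, uniformly in $b$.

Let $E_*$ be the weight \eqref{E} for $h=0$ and $\eps=\nu/V_*$. If $\|h\|_{C^{2,\alpha}}\le\delta_0$,
$|V-V_*|\le\delta_0$ and $\eps=\nu/V$, then $E\circ\Theta_h\asymp E_*$. By Lemmas \ref{lvor} and \ref{llin}
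there are constants $A_1,B_1$, independent of $A$ and $B$, such that $\xi=\zeta\circ\Theta_h$ satisfies
\begin{equation}\label{xi}
|\xi|\le\min(M,B_1E_*),\qquad \|\xi\|_{C^\alpha}\le A_1\nu^{-\alpha}.
\end{equation}
Now fix $A$ and $B$ so that \eqref{xi} implies \eqref{adm} for $\bar\zeta=\xi\circ\Theta_h^{-1}$. Let
$$
\mathcal K=\{(h,V,\xi):\ \|h\|_{C^{2,\alpha}}\le\delta_0,\ |V-V_*|\le\delta_0,\ \xi\mbox{ satisfies }\eqref{xi}\}.
$$
This set is convex. Since $E_*$ vanishes at infinity, it is compact for uniform convergence.

Given $(h,V,\xi)\in\mathcal K$, we solve \eqref{lin} with $\Gamma=\Gamma_h$, $\eps=\nu/V$ and
$\bar\zeta=\xi\circ\Theta_h^{-1}$. We then set $\xi'=\zeta\circ\Theta_h$ and
\begin{equation}\label{it}
(h',V',a,c)=\cF_b^{-1}\Big(bV^2\,\cR\circ\Theta_h,\ V\big(\cD(\Gamma_h)-\cE\big),\ 0,\ 0\Big).
\end{equation}
By Lemma \ref{lstress} and \eqref{f2}, the argument of $\cF_b^{-1}$ tends to zero in $C^\alpha\times\R^3$ as $\nu\to0$,
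uniformly on $\mathcal K$. Hence $(h,V,\xi)\mapsto(h',V',\xi')$ maps $\mathcal K$ into itself for $\nu\le\nu_1$.

We check that this map is continuous for uniform convergence, with $\nu$ fixed. Take a convergent sequence in
$\mathcal K$. By interpolation, $h$ converges in $C^{2,\alpha/2}$. By Lemmas \ref{lvel} and \ref{llin}, the pulled back
functions $\varphi$ are compact in $C^2_{loc}$ up to the boundary, and the functions $\zeta$ are compact in $C^0$
and, in the interior, in $C^1_{loc}$. Their behaviour at infinity is controlled uniformly. So any limit solves the
limiting problem \eqref{lin}, and by uniqueness the whole sequences converge. By \eqref{Phi} and \eqref{mod},
$\Phi$ and hence $\cR$ converge uniformly on the surface. The number $\cE$ converges by dominated convergence.
Finally, any limit point of $(h',V',a,c)$ in $C^{2,\alpha/2}\times\R^3$ lies in the closed ball where $\cF_b$ is
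injective, and it solves the limiting equation \eqref{it}. This proves continuity.

Schauder's theorem gives a fixed point. There $\zeta=\bar\zeta$, so Lemma \ref{ldrag} applies.
By \eqref{F} and \eqref{R}, equation \eqref{it} becomes
\begin{equation}\label{fix}
\cH+ax_1-c=bV^2\big(-p+2\eps\,n\cdot\DD(u)\cdot n\big),\qquad V\cE=|K|=\tfrac{4\pi}3 .
\end{equation}
We multiply the first equation by $n_1$ and integrate over $\Gamma$. The integrals of $\cH n_1$ and $n_1$ vanish,
and that of $x_1n_1$ equals $|K|$. By \eqref{drag},
$$
a|K|=bV^2\eps\,\cE=b\nu|K| .
$$
Thus $a=b\nu$, and $(v,q)=(Vu,V^2p)$ solves \eqref{main}. The estimates \eqref{est} follow from Lemma \ref{lvel}.
Since $\cF_b(z_*)\to0$ as $b\to b_*$, the convergence of $(h,V)$ follows from \eqref{it}. $\square$

\medskip
{\bf Proof of Theorem \ref{t1} for small $\nu$.} The unit sphere solves \eqref{lim} with $b_*=0$, $V_*=\frac19$
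and $c_*=2$. Consider
$$
\cG(h,a,c)=\Big(\cH+ax_1-c,\ \ |K|-\tfrac{4\pi}3,\ \ \int_Kx_1\,dx\Big).
$$
Its derivative at $(0,0,2)$ is
$$
(h,a,c)\mapsto\Big(-(\Delta_{S^2}+2)h+ax_1-c,\ \ \int_{S^2}h\,dS,\ \ \int_{S^2}x_1h\,dS\Big).
$$
On axisymmetric functions, both the kernel and the cokernel of $\Delta_{S^2}+2$ are spanned by $x_1$.
So this derivative is invertible from $C^{2+i,\alpha}\times\R^2$ to $C^{i,\alpha}\times\R^2$ for $i=0,1$.
The remaining component of $\cF_0$ has derivative $12\pi$ with respect to $V$. Hence the sphere is nondegenerate,
and Theorem \ref{t2} gives a solution for $\nu\le\nu_1$ and small $b$.

By \eqref{fix} and Lemma \ref{lstress}, $\cG(h,a,c)=O(b)$ in $C^\alpha\times\R^2$. Taking $\delta_0$ small enough for
$\cG$ to have a Lipschitz inverse, we get $\|h\|_{C^{2,\alpha}}\le Cb$ and $\cD(\Gamma)=12\pi+O(b)$.
Now Lemma \ref{lmoore} and \eqref{fix} give
$$
\frac1{9V}=\frac{\cE}{12\pi}=1-(m+o(1))\sqrt{\nu/V}+O(b),
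$$
which is equivalent to \eqref{LM}.

\medskip
{\bf Proof of Theorem \ref{t1} for $\nu\ge\nu_1$.} As in \cite{We,Se}, we prescribe the total force and let it
determine $V$. Let $\|h\|_{C^{3,\alpha}}\le\delta_1$ with $\delta_1$ small, and let
$\Omega^R=\Omega\cap\{|x|<R\}$, $R\ge5$. For $F\in C^\alpha$ we look for $(v,\tilde q,V)$ such that
\begin{equation}\label{st}
\begin{array}{l}
-\Delta v+\nabla\tilde q=F,\quad \dv v=0\ \mbox{ in }\Omega^R,\qquad v=Ve_1\ \mbox{ for }|x|=R,\\[2pt]
v\cdot n=0,\quad n\cdot\DD(v)\cdot\tau=0\ \mbox{ on }\Gamma,\qquad \int_\Gamma\Sigma\,n_1\,dS=\frac{4\pi}3 .
\end{array}
\end{equation}
Here $\Sigma=-\tilde q+2n\cdot\DD(v)\cdot n$, and $\tilde q$ is normalized so that $\Sigma$ has mean zero on $\Gamma$.
The weak form is
\begin{equation}\label{weak}
2\int_{\Omega^R}\DD(v):\DD(v')\,dx=\int_{\Omega^R}F\cdot(v'-V'e_1)\,dx+\tfrac{4\pi}3V'
\end{equation}
for all $V'\in\R$ and all solenoidal $v'\in H^1$ with $v'\cdot n=0$ on $\Gamma$ and $v'=V'e_1$ for $|x|=R$.

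Extend $w=v-Ve_1$ by zero for $|x|>R$. By Korn's inequality modulo rigid motions in a collar of $\Gamma$,
$w$ can also be extended into $K$ so that $\|\DD(w)\|_{L_2}$ grows by a bounded factor. We apply the Korn and Sobolev
inequalities in $\R^3$, and the trace theorem to $w\cdot n=-Vn_1$. This gives
\begin{equation}\label{korn}
|V|+\|w\|_{L_6}+\|\nabla w\|_{L_2}\le C\|\DD(v)\|_{L_2(\Omega^R)},
\end{equation}
uniformly in $R$ and $h$. So \eqref{st} has a unique weak solution. The Stokes system with these boundary conditions is
elliptic, and the local $L_k$ and Schauder estimates hold for it \cite{ADN,SS}. Thus
$(v,\tilde q)\in C^{2,\alpha}\times C^{1,\alpha}$, and with $\Omega'=\Omega\cap\{|x|<3\}$,
\begin{equation}\label{loc}
\|\Sigma\|_{C^{1,\alpha}(\Gamma)}\le C\big(\|F\|_{C^\alpha(\Omega')}+\|v\|_{H^1(\Omega')}\big).
\end{equation}

From now on, fields and their norms are pulled back by $\Theta_h$. Given $h$ and a field $\bar v\in C^{1,\alpha}$,
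we solve \eqref{st} with $F=-\nu^{-1}\bar v\cdot\nabla\bar v$ and put
$$
N=1+\|\bar v\|^2_{C^{1,\alpha}(\Omega')}+\|v\|_{H^1(\Omega')} .
$$
Suppose that $\bar v=tv$ for some $t\in(0,1]$. Taking $v'=v$ in \eqref{weak}, the convective term vanishes and
\begin{equation}\label{en}
2\|\DD(v)\|_{L_2}^2=\tfrac{4\pi}3V .
\end{equation}
So the left-hand side of \eqref{korn} is bounded by an absolute constant. Since $\nu^{-1}\le\nu_1^{-1}$, the usual
bootstrap in the local Stokes estimates, starting from $F\in L_{3/2,loc}$, bounds $v$ in $C^{2,\alpha}$. In particular
$N\le N_0$, where $N_0$ is independent of $R,h,t$ and $\nu$.

Define a map $(h,\bar v)\mapsto(h',v)$ by
$$
(h',a,c)=\cG^{-1}\big(b\nu\min(1,N_0/N)\,\Sigma,\ 0,\ 0\big).
$$
By \eqref{loc}, $\|h'\|_{C^{3,\alpha}}\le Cb\nu\le\delta_1$ if $c_0$ is small. We give the ball
$\|h\|_{C^{3,\alpha}}\le\delta_1$ the topology of uniform convergence, in which it is compact.
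The map is continuous, by compactness and uniqueness as in the previous proof. It sends bounded sets to relatively
compact sets, because $v$ is bounded in $C^{2,\alpha}$ on them. Lemma \ref{lls} in the Appendix gives a fixed point.
There $N\le N_0$, so $\cH+ax_1-c=b\nu\Sigma$. Multiplying by $n_1$ and integrating, we again find $a=b\nu$.
Thus \eqref{main}$_{1,2,3}$ hold in $\Omega^R$ with $q=\nu\tilde q$, and $|K|=\frac{4\pi}3$.

To bound $V$ from below, take in \eqref{weak} a fixed solenoidal field $v'$ that vanishes near $\Gamma$ and equals
$e_1$ for $|x|\ge3$. By \eqref{korn} this gives $\frac{4\pi}3\le C(\|\DD(v)\|_{L_2}+\|\DD(v)\|_{L_2}^2)$,
and \eqref{en} gives $V\ge C^{-1}$.

Finally let $R\to\infty$. The local bounds allow us to pass to the limit in the equations and the boundary
conditions along a subsequence. The limit $v-Ve_1$ belongs to $L_6$ and is uniformly continuous, so it tends to zero at
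infinity. The proof of Theorem \ref{t1} is complete. $\square$

\section{Appendix}

\textbf{Vorticity on the boundary.} Let $\tau=(n_r,-n_1)$ be the tangent to the meridian, so that
$\partial_\tau n=\kappa\tau$. Since $\varphi=0$ on $\Gamma$, \eqref{u} gives $u\cdot n=0$ and
$u\cdot\tau=r\partial_n\varphi$. As in \cite{Pi}, we differentiate the first identity along $\tau$ and get
$n\cdot\partial_\tau u=-\kappa\,u\cdot\tau$. Also $r\Delta_5\varphi=\tau\cdot\partial_nu-n\cdot\partial_\tau u$. Therefore
\begin{equation}\label{bv}
2\,n\cdot\DD(u)\cdot\tau=\tau\cdot\partial_nu+n\cdot\partial_\tau u=r\,(\Delta_5\varphi-2\kappa\,\partial_n\varphi).
\end{equation}
The azimuthal component of the stress vanishes because there is no swirl.

\medskip
\textbf{Proof of Lemma \ref{lpot}.} The function $1-2\varphi_0$ is the capacitary potential of $\R^5\setminus\Omega_5$.
Pulled back by $\Theta_h$, the Laplacian becomes an operator with $C^{\alpha'}$ coefficients that depend smoothly on
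$h\in C^{2,\alpha'}$. It is unchanged outside a fixed ball. Consider it on the $C^{2,\alpha'}$ functions that are harmonic
outside this ball and vanish at infinity. Together with the trace, it is an isomorphism onto the product of the
$C^{\alpha'}$ functions vanishing outside the ball and the $C^{2,\alpha'}$ boundary data. This gives the smooth dependence.
The admissible $h$ form a compact set in $C^{2,\alpha/2}$, so the lower bounds below are uniform in $h$.

The bounds on $\varphi_0$ follow from the Schauder estimates, comparison with $|x|^{-3}$ and Hopf's lemma.
The formula for $\Delta_5s$ follows from \eqref{u}. On $\Gamma$ we have $|U|=r\partial_n\varphi_0\asymp r$, and on the axis
$|U|=2\varphi_0$. Near a pole $|U_r|\asymp r$ and $U_1=2\varphi_0+O(r^2)$, so $|U|\asymp r+d\asymp\rho$.
As $U\to e_1$ at infinity, it remains to show that $\psi_0$ has no critical point in $\Omega_2$.

The function $\psi_0$ is analytic and positive in $\Omega_2$, vanishes on $\partial\Omega_2$, and solves
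$\Delta^*\psi_0=0$. Let $t>0$. By the maximum principle, $\{\psi_0>t\}$ has no bounded component.
Far from the bubble $\psi_0\sim r^2/2$ and $\partial_r\psi_0>0$, so this set is connected. For the same reasons each
component of $\{\psi_0<t\}$ reaches the connected curve $\partial\Omega_2$, so that set is connected too.
At a critical point on the level $t$, the leading Taylor term of $\psi_0-t$ would be a harmonic polynomial of degree at
least two. The two sets would then alternate in at least four sectors around the point. By the Jordan curve theorem,
they could not both be connected. $\square$

\medskip
In Section \ref{s5} we used the Leray--Schauder alternative in the following form, see \cite{GD}.

\begin{lem}\label{lls}
Let $\mathcal C$ be a closed convex subset of a Banach space with $0\in\mathcal C$. Let $T:\mathcal C\to\mathcal C$ be
continuous and map bounded sets to relatively compact sets. If the solutions of $z=tT(z)$, $0<t<1$, form a bounded set,
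then $T$ has a fixed point.
\end{lem}

\begin{thebibliography}{99}
\footnotesize
\bibitem{ADN} S.~Agmon, A.~Douglis, L.~Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial
differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964), 35--92.
\bibitem{Be} J.~Bemelmans, \emph{Liquid drops in a viscous fluid under the influence of gravity and surface tension},
Manuscripta Math. 36 (1981), 105--123.
\bibitem{CWW} R.~M.~Chen, D.~Wang, W.~Wang, \emph{Inviscid limit of steady Navier--Stokes equations with Navier friction
boundary conditions in a periodic channel}, arXiv:2611.31652.
\bibitem{CMR} T.~Clopeau, A.~Mikeli\'c, R.~Robert, \emph{On the vanishing viscosity limit for the 2D incompressible
Navier--Stokes equations with the friction type boundary conditions}, Nonlinearity 11 (1998), 1625--1636.
\bibitem{EKS} T.~Eiter, M.~Kyed, Y.~Shibata, \emph{Falling drop in an unbounded liquid reservoir: steady-state solutions},
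J. Math. Fluid Mech. 25 (2023).
\bibitem{Ga} G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations:
Steady-State Problems}, 2nd ed., Springer, New York, 2011.
\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, Berlin, 2001.
\bibitem{GD} A.~Granas, J.~Dugundji, \emph{Fixed Point Theory}, Springer, New York, 2003.
\bibitem{KL} I.~S.~Kang, L.~G.~Leal, \emph{The drag coefficient for a spherical bubble in a uniform streaming flow},
Phys. Fluids 31 (1988), 233--237.
\bibitem{Le} V.~G.~Levich, \emph{Physicochemical Hydrodynamics}, Prentice-Hall, Englewood Cliffs, 1962.
\bibitem{MVK} M.~Miksis, J.-M.~Vanden-Broeck, J.~B.~Keller, \emph{Axisymmetric bubble or drop in a uniform flow},
J. Fluid Mech. 108 (1981), 89--100.
\bibitem{Mo1} D.~W.~Moore, \emph{The boundary layer on a spherical gas bubble}, J. Fluid Mech. 16 (1963), 161--176.
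\bibitem{Mo2} D.~W.~Moore, \emph{The velocity of rise of distorted gas bubbles in a liquid of small viscosity},
J. Fluid Mech. 23 (1965), 749--766.
\bibitem{MR} P.~B.~Mucha, R.~Rautmann, \emph{Convergence of Rothe's scheme for the Navier--Stokes equations with slip
conditions in 2D domains}, ZAMM Z. Angew. Math. Mech. 86 (2006), 691--701.
\bibitem{Ni} W.-M.~Ni, \emph{On the existence of global vortex rings}, J. Analyse Math. 37 (1980), 208--247.
\bibitem{PZ} X.~Pan, J.~Zhao, \emph{Vanishing viscosity limit of the 2D stationary Navier--Stokes equations outside a
rotating disc and its application}, arXiv:2511.12953.
\bibitem{Pi} T.~Piasecki, \emph{On an inhomogeneous slip-inflow boundary value problem for a steady flow of a viscous
compressible fluid in a cylindrical domain}, arXiv:0907.0716.
\bibitem{Se} D.~Serre, \emph{Chute libre d'un solide dans un fluide visqueux incompressible. Existence},
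Japan J. Appl. Math. 4 (1987), 99--110.
\bibitem{So} V.~A.~Solonnikov, \emph{On the problem of a steady fall of a drop in a liquid medium},
J. Math. Fluid Mech. 1 (1999), 326--355.
\bibitem{SS} V.~A.~Solonnikov, V.~E.~\v S\v cadilov, \emph{On a boundary value problem for a stationary system of
Navier--Stokes equations}, Proc. Steklov Inst. Math. 125 (1973), 186--199.
\bibitem{St} H.~A.~Stone, \emph{An interpretation of the translation of drops and bubbles at high Reynolds numbers in
terms of the vorticity field}, Phys. Fluids A 5 (1993), 2567--2569.
\bibitem{UY} M.~R.~Ukhovskii, V.~I.~Yudovich, \emph{Axially symmetric flows of ideal and viscous fluids filling the whole
space}, J. Appl. Math. Mech. 32 (1968), 52--61.
\bibitem{We} H.~F.~Weinberger, \emph{On the steady fall of a body in a Navier--Stokes fluid},
Proc. Sympos. Pure Math. 23 (1973), 421--439.
\end{thebibliography}
\end{document}
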